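\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\PP}{\mathscr P}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\allowdisplaybreaks

\title{\bf Spitzer's Law and the Onset of Electron Runaway for the Landau Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
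We derive Ohm's law, with the conductivity of Spitzer and H\"arm, from the nonlinear homogeneous Landau--Coulomb equation for electrons among fixed ions in a weak electric field. The result holds for weak solutions with arbitrarily large initial entropy, and up to the time at which Joule heating makes the limiting temperature infinite. We prove that this time is exactly the onset of runaway: afterwards the electrons accelerate freely to leading order. For a constant field of strength $\ep$ the onset time is asymptotic to $3/(\sigma\sqrt{T_0}\,\ep^{2})$, where $\sigma$ is the Spitzer constant and $T_0$ the initial temperature. The only additional assumption is that the initial mass at speeds above $r$ is $o(r^{-4})$, and this assumption is shown to be necessary.
\end{abstract}

\section{Introduction}

The electrical resistance of a fully ionized plasma is due to Coulomb collisions. When the plasma is homogeneous and the ions are infinitely heavy, the velocity density $F_s$ of the electrons in a field $\mathsf E$ solves
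\begin{equation}\label{E0}
\partial_sF+\mathsf E\cdot\nabla F=Q(F,F)+LF,\qquad v\in\R^3 .
\end{equation}
Here, with $\Pi(z)=I-z\otimes z/|z|^2$, $a(z)=\Pi(z)/|z|$ and the ion charge $Z>0$,
\[
Q(f,f)=\dv\int_{\R^3}a(\cdot-w)\{f(w)\nabla f-f\nabla f(w)\}\dd w,\qquad Lf=Z\dv(a\nabla f).
\]
Let $M_T(v)=(2\pi T)^{-3/2}\ee^{-|v|^2/2T}$. By linearizing \eqref{E0} at $M_T$, Spitzer and H\"arm \cite{SH} found the current
\begin{equation}\label{Ohm}
\int vF\dd v\approx\sigma T^{3/2}\mathsf E ,
\end{equation}
where $\sigma$ depends only on $Z$. This is Spitzer's law.

The law cannot describe a steady state. Collisional friction decreases with speed, so electrons faster than a multiple of $|\mathsf E|^{-1/2}$ tend to run away; see Dreicer \cite{Dr}. At fixed temperature this loss is exponentially slow in $1/|\mathsf E|$, according to the asymptotic analysis of \cite{KB}. But the current also heats the plasma, and heating raises the conductivity; see Gurevich \cite{Gu} for this thermal instability. The heating takes place on the time scale $|\mathsf E|^{-2}$. We therefore put $\mathsf E(s)=\ep E(\ep^2s)$ and $f^\ep_t=F_{t/\ep^2}$, so that
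\begin{equation}\label{E1}
\ep^2\partial_tf^\ep+\ep E(t)\cdot\nabla f^\ep=Q(f^\ep,f^\ep)+Lf^\ep,\qquad f^\ep_0=f_0 .
\end{equation}
Formally, \eqref{Ohm} and the energy balance give
\begin{equation}\label{ODE}
\tfrac32T'=\sigma T^{3/2}|E|^2,
\end{equation}
whose solution explodes in finite time for every nonzero constant field. The problem is to decide whether \eqref{Ohm} and \eqref{ODE} follow from the nonlinear equation, and what the explosion means for its solutions.

Formal derivations of plasma transport coefficients are given in \cite{DL}. For the semiconductor Boltzmann equation, a related diffusion limit was proved in \cite{BDG} under a priori assumptions on the solutions. For the Landau equation without field and ions, weak solutions were constructed in \cite{V}, their entropy dissipation and relaxation were studied in \cite{De,CDH}, and blow-up was excluded in \cite{GS}. The closest rigorous work that we know is by He, H\"ofer, Ji and Winter \cite{HHJW}. They describe runaway in a spatially inhomogeneous model of type \eqref{E0}, for perturbations of a Maxwellian. We know of no proof of \eqref{Ohm}--\eqref{ODE} for \eqref{E1}, even when $f_0$ is a Maxwellian, and of no rigorous determination of the onset time in a weak field.

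The purpose of this paper is to solve the problem for large data. We prove Spitzer's law up to the explosion time $t_*$ of \eqref{ODE}, prove free acceleration after $t_*$, and identify exactly the initial data for which this description holds in every field. The results concern the homogeneous equation and give no rate of convergence.

To define solutions, write $z=v-w$ and $g=g(v)$, $g_*=g(w)$. For a probability density $f$ and vector fields $X,Y$, let
\[
\cQ_f(X,Y)=\frac12\iint ff_*\,(X-X_*)\cdot a(z)(Y-Y_*),\qquad
\cL_f(X,Y)=Z\int f\,X\cdot a(v)Y,
\]
and $\cB_f=\cQ_f+\cL_f$. We abbreviate $\cB_f(X,X)$ to $\cB_f(X)$, and likewise for $\cQ_f,\cL_f$. Since $a(z)z=0$, these forms do not change when a multiple of $v$ is added to $X$. Let $H(f)=\int f\log f$ and $\Ent(f|g)=\int f\log (f/g)$. If $\sqrt f\in H^1_{loc}$, let $\xi=\nabla f/f$ on $\{f>0\}$ and $\xi=0$ elsewhere. The following is a version of Villani's H-solutions \cite{V}.

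\begin{defn}\label{D}
A measurable family $(f_t)_{t\ge0}$ of probability densities starting at $f_0$ is a solution of \eqref{E1} if the following hold.
\begin{enumerate}
\item[(1)] $\sqrt{f_t}\in H^1_{loc}$ for a.e.\ $t$; $\int|v|^2f_t$ is locally bounded and $\int|v|^{-1}f_t$ is locally integrable in $t$.
\item[(2)] With $D(t):=\ep^{-2}\cB_{f_t}(\xi_t)$, for $s=0$ and for a.e.\ $s>0$,
\begin{equation}\label{EI}
H(f_t)+\int_s^tD(r)\dd r\le H(f_s),\qquad t\ge s .
\end{equation}
\item[(3)] For every $\varphi\in C^2(\R^3)$ with bounded Hessian, $\int\varphi f_t$ is locally absolutely continuous on $[0,\infty)$ and
\begin{equation}\label{WF}
\ep^2\frac{\mathrm d}{\mathrm dt}\int\varphi f_t=\ep\int E\cdot\nabla\varphi\,f_t-\cB_{f_t}(\xi_t,\nabla\varphi).
\end{equation}
\end{enumerate}
\end{defn}

The last term is integrable by the Cauchy--Schwarz inequality. Our results apply to every solution, so neither uniqueness nor further regularity is needed. The temperature and the scaled current are
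\[
T_\ep(t)=\frac13\int|v|^2f^\ep_t,\qquad J_\ep(t)=\frac1\ep\int vf^\ep_t .
\]
Taking $\varphi=|v|^2$ in \eqref{WF} gives
\begin{equation}\label{EN}
\tfrac32T_\ep'=E\cdot J_\ep .
\end{equation}

There are two main difficulties. First, the entropy dissipation controls $J_\ep$ only through the fifth moment of $f^\ep$. This moment may be infinite, and friction cannot control it at speeds beyond $\ep^{-1/2}$. We use a Lyapunov function which grows like $|v|^8$ below that speed and is constant above it. It bounds the truncated fifth moment, and it shows that the mass above the critical speed is $o(\ep^2)$. Second, no expansion around a Maxwellian is available after $t_*$. There we prove an inequality which makes the ion friction exponentially small in the entropy already produced. The total momentum lost to the ions is then bounded by a convergent integral.

In Section 2 we estimate the entropy dissipation and construct solutions. Section 3 proves Spitzer's law before $t_*$, and Section 4 proves runaway after $t_*$. Section 5 shows that the condition on the initial tail is necessary.

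\section{Entropy dissipation and existence of solutions}

The following assumptions are in force throughout, and $\ep\in(0,1]$.
\begin{enumerate}
\item[$(H1)$] (Data) $f_0$ is a probability density with $T_0:=\frac13\int|v|^2f_0<\infty$ and $H(f_0)<\infty$.
\item[$(H2)$] (Field) $E:[0,\infty)\to\R^3$ is bounded and measurable.
\end{enumerate}

\subsection{Main result}

\begin{thm}\label{T1}
Assume $(H1)$ and $(H2)$. For every $\ep$, equation \eqref{E1} has a solution.
\end{thm}

The proof uses two lemmas which will also be needed for the limit $\ep\to0$.

\subsection{Coercivity and compactness}

Let $\PP_\Lambda$ be the set of probability densities with $\int|v|^2f\le\Lambda$ and $H(f)\le\Lambda$. It is tight and uniformly integrable. Let $\jap v=(1+|v|^2)^{1/2}$. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put
\[
a_n(z)=\frac{|z|^2I-z\otimes z}{(|z|^2+1/n)^{3/2}},\qquad a_1\le a_n\le a,
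\]
and define $\cB^n_f$ with $a_n$ in place of $a$. Note that $X\cdot a_1(z)X=|z\times X|^2\jap z^{-3}$.

The next lemma is a variant of the estimates of Desvillettes \cite{De} and Carrapatoso, Desvillettes and He \cite{CDH}. The ion term permits a short proof.

\begin{lem}\label{L1}
There is $C=C(\Lambda,Z)$ such that for $f\in\PP_\Lambda$ and every vector field $X$ with $\cB^1_f(X)<\infty$, there is $\beta\in\R$ with
\begin{equation}\label{CO}
\int f\,|X+\beta v|^2\jap v^{-3}\le C\cB^1_f(X).
\end{equation}
If $\sqrt f\in H^1_{loc}$ and $X=\xi$, then also
\begin{equation}\label{FI}
\beta^2+\int|\nabla\sqrt f|^2\jap v^{-3}+\|\jap v^{-3}f\|_{L^3}\le C\{1+\cB^1_f(\xi)\}.
\end{equation}
\end{lem}

\begin{proof}
By tightness and uniform integrability, there are an annulus $A=\{1/k\le|w|\le k\}$ and $\kappa>0$, depending only on $\Lambda$, with the following property. For any two lines, the points of $A$ at distance at least $\kappa$ from both have $f$-mass at least $1/2$.

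Write $X=u(v)v+\Pi(v)X$ with $u$ scalar. The ion term gives $\int_Af|\Pi X|^2\le C\cB_f^1(X)$. Since $z\times(uv-u_*w)=(u-u_*)\,v\times w$, the electron term then gives
\[
\iint_{A\times A}ff_*|u-u_*|^2|v\times w|^2\le C\cB^1_f(X).
\]
For $v,v'\in A$, averaging over those $w$ which are far from the lines $\R v$ and $\R v'$ yields
\[
|u(v)-u(v')|^2\le C\int_Af_*\big\{|u(v)-u_*|^2|v\times w|^2+|u(v')-u_*|^2|v'\times w|^2\big\}\dd w .
\]
So the variance of $u$ under the normalized measure $1_Af\dd v$ is at most $C\cB^1_f(X)$. Let $-\beta$ be its mean and $Y=X+\beta v$. Then $\int_Af|Y|^2\le C\cB^1_f(X)$.

Now let $v\in\R^3$. If $w\in A$ is at distance at least $\kappa$ from $v+\R Y(v)$, then
\[
\kappa|Y(v)|\le|z\times Y(v)|\le|z\times(X-X_*)|+|z||Y_*| .
\]
Square, multiply by $\jap v^{-3}ff_*$ and integrate. Since $\jap z\le C\jap v$ for $w\in A$, we obtain \eqref{CO}.

If $X=\xi$, test the identity $fY=\nabla f+\beta vf$ against $\chi(|v|/k)v$. This bounds $\beta$. The second bound in \eqref{FI} follows from \eqref{CO}, and the third from the Sobolev inequality for $\jap v^{-3/2}\sqrt f$.
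\end{proof}

\begin{lem}\label{L2}
Let $f_n\in\PP_\Lambda$ converge weakly to $f$, with $\sqrt{f_n}\in H^1_{loc}$ and $\sup_n\cB^1_{f_n}(\xi_n)<\infty$. Then $f_n\to f$ in $L^1$ and $H(f_n)\to H(f)$. If $\cB^1_{f_n}(\xi_n)\to0$, then $f=M_\theta$ for some $\theta\in(0,\Lambda/3]$, and the numbers $\beta_n$ of Lemma \ref{L1} converge to $1/\theta$.
\end{lem}

\begin{proof}
Convergence in $L^1$ follows from \eqref{FI}, Rellich's theorem and tightness. By the $L^3$ bound, $f_n\log f_n$ converges in $L^1_{loc}$. Comparing $f_n$ with $\ee^{-|v|}$ and $\ee^{|v|}$, we see that
\[
f_n|\log f_n|\le C\ee^{-|v|/2}+|v|f_n+\ee^{-|v|}f_n^3 .
\]
The integral of the right side over $\{|v|>r\}$ tends to zero as $r\to\infty$, uniformly in $n$. Hence $H(f_n)\to H(f)$. In the last case, \eqref{CO} shows that $\nabla f+\beta vf=0$ for every limit point $\beta$ of the bounded sequence $\beta_n$. As $f$ is a probability density, $\beta>0$ and $f=M_{1/\beta}$.
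\end{proof}

To pass to limits in $\cB$, write $\cB_f(X,Y)=\langle q_f(X),q_f(Y)\rangle$, where
\[
q_f(X)=\Big(\sqrt{ff_*/2}\;a(z)^{1/2}(X-X_*),\ \sqrt{Zf}\,a(v)^{1/2}X\Big)\in L^2(\R^6)\times L^2(\R^3).
\]
Let $I$ be a bounded time interval. Suppose that $f^n\to f$ in $L^1(I\times\R^3)$, that $\sqrt{f^n}X_n\rightharpoonup\sqrt fX$ in $L^2(I\times B)$ for every ball $B$, and that $\int_I\cB_{f^n}(X_n)\dd t$ is bounded. Then
\begin{equation}\label{WC}
q_{f^n}(X_n)\rightharpoonup q_f(X)\quad\text{weakly in }L^2 .
\end{equation}
Indeed, it suffices to use bounded test functions with compact support away from $\{z=0\}$, respectively $\{v=0\}$. Each term is then the product of a strongly and a weakly convergent factor. The same holds if the $n$th term is defined with $a_n$.

\subsection{Proof of Theorem \ref{T1}}

By scaling we may take $\ep=1$. Choose probability densities $f_0^n\in C_c^\infty$ with $f_0^n\to f_0$ in $L^1(\jap v^2\mathrm dv)$ and $H(f_0^n)\to H(f_0)$. Let $b_n=\dv a_n$, and consider
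\[
\mathrm dV_t=\{E(t)+(2b_n*\mu_t+Zb_n)(V_t)\}\dd t+\sqrt{2(a_n*\mu_t+Za_n+I/n)(V_t)}\dd W_t ,
\]
where $W$ is a Brownian motion, $\mu_t$ is the law of $V_t$, and $\mu_0=f^n_0\dd v$. The coefficients are bounded, and Lipschitz in the position and in the law for the $L^2$-Wasserstein distance. Such a distribution dependent SDE has a unique solution for every square integrable initial value; see \cite[Theorem 2.1]{W}.

With $\mu_t$ frozen, the Fokker--Planck equation is linear and uniformly parabolic, and its coefficients have bounded $v$-derivatives of all orders. So $\mu_t$ has a Schwartz density $f^n_t$, with locally bounded seminorms. It solves \eqref{E1} with $a_n$ in place of $a$ and the additional term $n^{-1}\Delta f^n$. In particular, \eqref{EI} holds for all $s$ with $D_n=\cB^n_{f^n}(\xi^n)$, and \eqref{WF} holds with $\cB^n$ and the additional term $n^{-1}\int\Delta\varphi\,f^n$.

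Work on a bounded time interval. The choice $\varphi=|v|^2$ shows that $f^n_t\in\PP_\Lambda$ for some $\Lambda$, and then $\int D_n\dd t\le C$. For
\begin{equation}\label{PSI}
\Psi_r(v)=|v|^2\{1-\chi(2|v|/r)\},\qquad r\ge1,
\end{equation}
the Hessian is bounded uniformly in $r$. The Cauchy--Schwarz inequality gives $|\frac{\mathrm d}{\mathrm dt}\int\Psi_rf^n|\le Cr^{-1/2}(1+\sqrt{D_n})$. Thus the energy has uniformly small tails.

For $\varphi\in C_c^\infty(\R^3\setminus\{0\})$, the derivative of $\int\varphi f_t^n$ is bounded in $L^2(\mathrm dt)$. By uniform integrability, a subsequence satisfies $f^n_t\rightharpoonup f_t$ in $L^1$ for every $t$. The set $\{D_n>N\}$ has measure at most $C/N$. So Lemma \ref{L2} implies that $\|f^n_t-f_t\|_1+|H(f_t^n)-H(f_t)|\to0$ in measure, and for a.e.\ $t$ along a further subsequence.

By \eqref{FI}, $\sqrt{f^n}$ is bounded in $L^2(\mathrm dt;H^1_{loc})$, and $\iint|v|^{-3/2}f^n\dd v\dd t\le C$. This gives part (1) of Definition \ref{D}. Part (2) follows from \eqref{WC} and lower semicontinuity. For part (3), the squares of the two components of $q_{f^n}(\nabla\varphi)$, defined with $a_n$, are bounded by $C(|v|+|w|)f^nf^n_*$ and $C(|v|+|v|^{-1})f^n$. These bounds converge in $L^1$, so $q_{f^n}(\nabla\varphi)\to q_f(\nabla\varphi)$ strongly. We can therefore pass to the limit in the integrated form of \eqref{WF}. A diagonal argument in the time interval completes the proof. \qed

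\section{Ohm's law and Joule heating}

We now impose a condition on the fast electrons present initially.
\begin{enumerate}
\item[$(H3)$] (Tail) $\displaystyle\lim_{r\to\infty}r^4\int_{|v|>r}f_0\dd v=0$.
\end{enumerate}
It holds in particular when $f_0$ has a finite fourth moment.

\subsection{Main result}

The Spitzer constant is
\begin{equation}\label{SIG}
\sigma=\sup_{\varphi\in C_c^\infty(\R^3)}\Big\{2\int\partial_1\varphi\,M_1-\cB_{M_1}(\nabla\varphi)\Big\}.
\end{equation}
This is the variational form of the linear problem solved numerically in \cite{SH}. We show below that $0<\sigma\le8\sqrt{2/\pi}/Z$. The solution of \eqref{ODE} starting at $T_0$, and its life time, are
\[
T(t)=\Big(T_0^{-1/2}-\frac\sigma3\int_0^t|E|^2\Big)^{-2},\qquad
t_*=\inf\Big\{t\ge 0:\int_0^t|E|^2\ge\frac3{\sigma\sqrt{T_0}}\Big\}\in(0,\infty].
\]

\begin{thm}\label{T2}
Assume $(H1)$--$(H3)$, and let $f^\ep$ be any solutions of \eqref{E1}. For $0<\underline t<\bar t<t_*$, as $\ep\to0$,
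\begin{gather}
\int_0^{\bar t}\big|J_\ep-\sigma T^{3/2}E\big|\dd t\to0,\label{R1}\\
\sup_{0\le t\le\bar t}|T_\ep(t)-T(t)|\to0,\qquad
\sup_{\underline t\le t\le\bar t}\Ent(f^\ep_t|M_{T(t)})\to0 .\label{R2}
\end{gather}
\end{thm}

We first study the linear problem and then the fast electrons.

\subsection{The Spitzer--H\"arm problem}

The field $|v|^2\Pi(v)e$ is tangent to spheres and has divergence $-2v\cdot e$. So, for smooth radial $\zeta$ with compact support and $\sqrt f\in H^1_{loc}$,
\begin{equation}\label{CU}
\int\zeta vf=\frac12\int\zeta|v|^2\Pi(v)\xi\,f,\qquad
\Big|\int\zeta vf\Big|^2\le\frac{\cL_f(\xi)}{4Z}\int\zeta^2|v|^5f .
\end{equation}

\begin{lem}\label{L3}
We have $0<\sigma\le8\sqrt{2/\pi}/Z$. Let $\theta>0$ and $E\in\R^3$. Suppose that $G\in L^2_{loc}$ is a gradient, $\cB_{M_\theta}(G)<\infty$, and
\begin{equation}\label{CELL}
\cB_{M_\theta}(G,\nabla\varphi)=\int E\cdot\nabla\varphi\,M_\theta,\qquad\varphi\in C_c^\infty(\R^3\setminus\{0\}).
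\end{equation}
Then
\[
\cB_{M_\theta}(G)=\sigma\theta^{1/2}|E|^2,\qquad\frac12\int|v|^2\Pi(v)G\,M_\theta=\sigma\theta^{3/2}E .
\]
\end{lem}

\begin{proof}
The substitution $G(v)=\sqrt\theta\,\tilde G(v/\sqrt\theta)$ reduces the statement to $\theta=1$. Write $M=M_1$ and $\bar a=a*M$. Since $a(z)v=a(z)w$, we have $\operatorname{tr}\bar a+v\cdot\bar av\le C\jap v^{-1}$. Hence
\[
\cB_M(X)\le2\int M\,X\cdot\bar aX+\cL_M(X)\le C\|X\|^2,\qquad
\|X\|^2:=\int M\Big\{\frac{|X|^2}{\jap v^3}+\frac{|\Pi(v)X|^2}{|v|}\Big\}.
\]
Anisotropic norms of this kind are familiar from \cite{G}.

Let $X$ be a locally square integrable gradient with $\cB_M(X)<\infty$. By Lemma \ref{L1}, $X+\beta v=\nabla g$ with $\|\nabla g\|<\infty$ for some $\beta$. Truncate the values of $g$, multiply by radial cutoffs at zero and infinity, and mollify. Each step converges in $\|\cdot\|$: a cutoff at radius $r$ near zero has squared gradient of integral $O(r)$, and $\Pi$ annihilates this gradient. Thus the gradients of the test functions in \eqref{CELL} are dense for the seminorm $\cB_M^{1/2}$ among all such $X$. Let $\mathcal H$ be the resulting Hilbert space.

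Put $\ell(X)=\frac12\int|v|^2\Pi X\,M$. For $e\in\R^3$,
\[
|e\cdot\ell(X)|^2\le\frac{|e|^2}{6Z}\,\cL_M(X)\int|v|^5M\le\frac{8\sqrt{2/\pi}}Z\,|e|^2\,\cB_M(X).
\]
For $\varphi\in C_c^\infty$, integration by parts gives $\ell(\nabla\varphi)=\int v\varphi M=\int\nabla\varphi\,M$. So $e\cdot\ell$ has a Riesz representative $G_e\in\mathcal H$, which is nonzero if $e\ne0$. By \eqref{SIG} and rotation invariance, $\|G_e\|^2_{\mathcal H}=\sigma|e|^2$. This proves the bounds on $\sigma$. Equation \eqref{CELL} says that $G=G_E$ in $\mathcal H$. Hence $\cB_M(G)=\sigma|E|^2$ and, by polarization, $e\cdot\ell(G)=\sigma e\cdot E$.
\end{proof}

\subsection{Estimates for the fast electrons}

We treat collisions with small relative velocity by the entropy dissipation, and the others by integration by parts. Let $[\varphi](v,w)$ be the supremum of $\|\nabla^2\varphi\|$ on the segment from $v$ to $w$, and put
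\[
\cK\varphi(v,w)=a(z):\nabla^2\varphi(v)-\frac{4z\cdot\nabla\varphi(v)}{|z|^3}.
\]
Then
\begin{equation}\label{SY}
|\cK\varphi(v,w)+\cK\varphi(w,v)|\le8[\varphi]/|z| .
\end{equation}

\begin{lem}\label{L4}
Let $f$ be a probability density with finite energy, $\sqrt f\in H^1_{loc}$ and $\cQ_f(\xi)<\infty$. For $\lambda>0$ and $\varphi\in C^2$ with bounded Hessian,
\[
-\cQ_f(\xi,\nabla\varphi)=\iint_{|z|>\lambda}ff_*\,\cK\varphi+\cR,\qquad
\cR^2\le\lambda\,\cQ_f(\xi)\iint_{|z|\le\lambda}ff_*[\varphi]^2 .
\]
\end{lem}

\begin{proof}
Let $\cR$ be the contribution of $\{|z|\le\lambda\}$; its bound is the Cauchy--Schwarz inequality. In the rest write $ff_*(\xi-\xi_*)=(\nabla_v-\nabla_w)(ff_*)$, and integrate by parts using $\dv a=-2z/|z|^3$. The operator $a(z)(\nabla_v-\nabla_w)$ annihilates functions of $|z|$ and of $|v|^2+|w|^2$. So smooth cutoffs in these variables produce no error, and they are removed by dominated convergence.
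\end{proof}

Fix $\delta>0$ with $16\delta^2\|E\|_\infty\le1$, and set
\[
R=\delta\ep^{-1/2},\qquad m_t(r)=\int_{|v|>r}f^\ep_t,\qquad
\tau_\ep=\ep^2\int(|v|\wedge R)^8f_0=8\ep^2\int_0^Rr^7m_0(r)\dd r .
\]
We take $\ep$ so small that $R\ge4$. Condition $(H3)$ implies $\tau_\ep\to0$.

\begin{lem}\label{L5}
Assume $(H1)$ and $(H2)$. Let $t_\ep\le\bar t$ and suppose that $f^\ep_t\in\PP_\Lambda$ for $t\le t_\ep$. There is $C$, independent of $\ep$ and of $K\in[1,R]$, such that $\int_0^{t_\ep}D\le C$ and
\begin{equation}\label{TA}
\int_0^{t_\ep}\!\!\int_{K\le|v|\le R}|v|^5f^\ep_t\le C(\tau_\ep+K^{-2}),\qquad
\sup_{t\le t_\ep}m_t(R/8)\le C\ep^2(\tau_\ep+\ep).
\end{equation}
If $(H3)$ holds, then moreover
\begin{equation}\label{TB}
\lim_{\ep\to0}\ \sup_{t\le t_\ep}\Big\{\frac1\ep\int_{|v|>R/8}|v|f^\ep_t+\int_{|v|>R}|v|^2f^\ep_t\Big\}=0 .
\end{equation}
\end{lem}

\begin{proof}
The bound on $\int D$ follows from \eqref{EI} and $H(f^\ep_t)\ge-\frac32\log(2\pi\ee T_\ep(t))$.

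(a) Write $f=f^\ep_t$, $m=m_t$ and $r=|v|$. Define
\[
p(r)=\frac{r^9}{K^2+r^2},\qquad\phi(r)=p(r)\chi(r/R),\qquad\Phi(r)=\int_0^r\phi ,
\]
and regard $\Phi$ as a radial function of $v$. The function $p(r)/r$ is increasing and $p'\le9p/r$. So, with absolute constants,
\begin{equation}\label{PH}
\phi'\le\frac{9\phi}r,\qquad\|\nabla^2\Phi\|\le\frac{Cp(r)}r1_{\{r\le2R\}},\qquad
\Phi(r/20)\ge c\,rp(r)\ \text{ for }r\le20R .
\end{equation}
Put
\[
Y=\ep^2\int\Phi f,\qquad W=\int\frac{\phi(r)}{r^2}f,\qquad N=\int_{r\le20R}\frac{p(r)}{r^3}f .
\]
Split the last integral at $r_0\ge1$ and at $R$. On $R\le r\le20R$ we have $p(r)r^{-3}\le CR^{-4}\Phi(r)$. Therefore
\begin{equation}\label{NN}
N\le r_0^6K^{-2}+W/r_0+CY .
\end{equation}
We apply \eqref{WF} to $\Phi$. The ion term vanishes since $\Phi$ is radial. The field term is at most $4\ep R^2\|E\|_\infty W\le W/4$. For the electron term we use Lemma \ref{L4} with $\lambda=1$.

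(b) Let $\alpha$ be the angle between $v$ and $z$. By \eqref{PH},
\begin{align*}
\cK\Phi(v,w)&=\frac1{|z|}\Big\{(2-\sin^2\alpha)\frac\phi r+\phi'\sin^2\alpha\Big\}-\frac{4\phi\cos\alpha}{|z|^2}\\
&\le\frac\phi{r^2}\Big\{(2+8\sin^2\alpha)\frac r{|z|}-4\cos\alpha\,\frac{r^2}{|z|^2}\Big\}.
\end{align*}
If $|w|\le r/10$, then $\sin\alpha\le0.1$, $\cos\alpha\ge0.99$ and $r/|z|\ge10/11$, so the last bracket is at most $-1$. In this region $|z|>1$ whenever $r\ge2$, while $\phi/r^2\le CK^{-2}$ for $r<2$. If $|w|\ge10r$, the bracket is at most $2$. These two regions thus contribute at most
\[
\int f\,\frac{\phi}{r^2}\{-1+3m(r/10)\}+CK^{-2}\le-W+CN+CK^{-2},
\]
where we used $m(r/10)\le C/r$.

The remaining region $\{r/10<|w|<10r,\ |z|>1\}$ is symmetric in $v$ and $w$. On it, $[\Phi]\le Cp(r)/r$, and both $\cK\Phi(v,w)$ and $\cK\Phi(w,v)$ vanish if $r>20R$. By \eqref{SY} and $m(r/10)\le C/r^2$, it contributes at most $CN$.

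(c) Let $|z|\le1$. If $r<2$, then $[\Phi]\le CK^{-2}$. If $r\ge2$, then $|w|\ge r/2$, and \eqref{PH} gives
\[
[\Phi]^2\le C\frac{p(r)^2}{r^2}1_{\{r\le20R\}}\le C\frac{p(r)}{r^3}1_{\{r\le20R\}}\Phi(|w|).
\]
Since $\cQ_f(\xi)\le\ep^2D$, we get $\cR^2\le CD(NY+K^{-4})$. Hence $|\cR|\le N+CDY+C(1+D)K^{-2}$.

Combining (a)--(c), and choosing $r_0$ large in \eqref{NN}, we obtain
\[
Y'+\tfrac12W\le C(1+D)(Y+K^{-2}).
\]
As $Y(0)\le C\tau_\ep$, Gronwall's lemma gives $\sup Y+\int W\le C(\tau_\ep+K^{-2})$. The first bound in \eqref{TA} follows because $\phi\ge r^7/2$ on $[K,R]$. For the second, take $K=R$ and note that then $\Phi(R/8)\ge cR^8=c\delta^8\ep^{-4}$.

(d) Assume $(H3)$. Then $\sup_tm_t(R/8)=o(\ep^2)$, and the first term of \eqref{TB} is at most $\ep^{-1}(\Lambda m_t(R/8))^{1/2}=o(1)$. For the second, apply \eqref{WF} to the radial function $\Psi_R$ of \eqref{PSI}. Lemma \ref{L4} with $\lambda=1$ and \eqref{SY} give
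\[
\Big|\frac{\mathrm d}{\mathrm dt}\int\Psi_Rf\Big|\le\frac C\ep\int_{|v|>R/8}|v|f+C\Big(\frac1{\ep^2}+\frac{\sqrt D}\ep\Big)m(R/8).
\]
The right side tends to zero in $L^1(0,t_\ep)$, and $\int\Psi_Rf_0\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

We take weak limits in the scaled entropy dissipation, a method due to Bardos, Golse and Levermore \cite{BGL}. It suffices to show that every sequence $\ep\to0$ has a subsequence along which \eqref{R1} and \eqref{R2} hold. Fix $\Lambda>\max\{3T(\bar t),H(f_0)\}$ and let
\[
t_\ep=\bar t\wedge\inf\{t:3T_\ep(t)\ge\Lambda\}.
\]
Lemma \ref{L5} applies on $[0,t_\ep]$. We may assume $t_\ep\to t_1$.

(a) \emph{Compactness of the current.} Let $J^K_\ep=\ep^{-1}\int\chi(|v|/K)vf^\ep$. By \eqref{CU}, $|J_\ep^K|\le CK^{5/2}\sqrt D$. Apply \eqref{CU} also to $\zeta=\chi(2|v|/R)-\chi(|v|/K)$. With \eqref{TA} and \eqref{TB} we obtain
\begin{equation}\label{UI}
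\limsup_{\ep\to0}\int_0^{t_\ep}\Big\{|J_\ep-J_\ep^K|+\int_{|v|>K}|v|^2f^\ep_t\Big\}\dd t\le\frac CK .
\end{equation}
In particular the sequence $J_\ep1_{[0,t_\ep]}$ is uniformly integrable. Along a subsequence it converges weakly in $L^1$ to some $J$. By \eqref{EN}, uniformly on $[0,\bar t]$,
\begin{equation}\label{TH}
T_\ep(t\wedge t_\ep)\to\theta(t):=T_0+\frac23\int_0^tE\cdot J .
\end{equation}
The entropy bound shows that $\theta$ is bounded away from zero.

(b) \emph{The limiting density.} Let $\beta_\ep(t)$ be given by Lemma \ref{L1} for $f^\ep_t$ and $\xi_t^\ep$; it is measurable by its construction. Since $\int_0^{t_\ep}\ep^2D\to0$, we may assume $\ep^2D(t)\to0$ for a.e.\ $t<t_1$. For such $t$, Lemma \ref{L2} gives $\liminf\beta_\ep\ge3/\Lambda$ and $\|f^\ep_t-M_{1/\beta_\ep}\|_1\to0$. By the bound on the energy tails in \eqref{UI}, $T_\ep-1/\beta_\ep\to0$ in measure. So, along a further subsequence, for a.e.\ $t<t_1$,
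\begin{equation}\label{AE}
\beta_\ep(t)\to1/\theta(t),\qquad f^\ep_t\to M_{\theta(t)}\ \text{in }L^1,\qquad H(f^\ep_t)\to H(M_{\theta(t)}).
\end{equation}

(c) \emph{The limiting current.} Let $S_\ep=\{t\le t_\ep:\ep^2D(t)\le1\}$. By \eqref{FI}, $\beta_\ep$ is uniformly bounded on $S_\ep$. The set $[0,t_\ep]\setminus S_\ep$ has measure $O(\ep^2)$, so the integral of $\sqrt D$ over it is $O(\ep)$. Put
\[
G_\ep=\ep^{-1}(\xi^\ep+\beta_\ep v)1_{S_\ep}(t).
\]
By \eqref{CO}, we may assume that $\sqrt{f^\ep}G_\ep$ converges weakly in $L^2((0,t_1)\times\R^3;\jap v^{-3}\mathrm dv\,\mathrm dt)$. Write the limit as $\sqrt{M_\theta}\,G$. On $S_\ep$,
\[
\ee^{\beta_\ep|v|^2/4}\sqrt{f^\ep}\,G_\ep=\frac2\ep\nabla\big(\ee^{\beta_\ep|v|^2/4}\sqrt{f^\ep}\big)
\]
is curl free. By \eqref{AE}, its local weak limit is $(2\pi\theta)^{-3/4}G$. Hence $G(t,\cdot)$ is a gradient for a.e.\ $t$. Also $\cB_{f^\ep}(G_\ep)=D1_{S_\ep}$, so \eqref{WC} gives
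\begin{equation}\label{QW}
q_{f^\ep}(G_\ep)\rightharpoonup q_{M_\theta}(G).
\end{equation}

Let $\varphi\in C_c^\infty(\R^3\setminus\{0\})$. The functions $a(z)^{1/2}(\nabla\varphi-\nabla\varphi_*)$ and $a^{1/2}\nabla\varphi$ are bounded, so $q_{f^\ep}(\nabla\varphi)\to q_{M_\theta}(\nabla\varphi)$ strongly. Divide \eqref{WF} by $\ep$ and let $\ep\to0$ in the sense of distributions on $(0,t_1)$. The left side tends to zero. Using a countable dense family of $\varphi$, we find that \eqref{CELL} holds for a.e.\ $t$.

By \eqref{CU}, $J^K_\ep$ converges weakly to $\frac12\int\chi(|v|/K)|v|^2\Pi G\,M_\theta$. Letting $K\to\infty$ and using \eqref{UI} and Lemma \ref{L3}, we obtain
\[
J=\sigma\theta^{3/2}E,\qquad\cB_{M_\theta}(G)=\sigma\theta^{1/2}|E|^2\qquad\text{a.e.\ on }(0,t_1).
\]
Thus $\theta$ solves \eqref{ODE}, and $\theta=T$ on $[0,t_1]$. If $t_\ep<\bar t$ infinitely often, \eqref{TH} would give $3T(t_1)=\Lambda$, which is impossible. So $t_\ep=\bar t$ eventually, and the first limit in \eqref{R2} follows.

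(d) \emph{Strong convergence.} Call $s\in(0,\bar t)$ good if \eqref{AE} holds at $s$ and \eqref{EI} holds from $s$ for every member of the sequence. Almost every $s$ is good. For good $s<s'$,
\[
\limsup_{\ep\to0}\int_s^{s'}D\le\frac32\log\frac{T(s')}{T(s)}=\int_s^{s'}\sigma T^{1/2}|E|^2=\int_s^{s'}\cB_{M_T}(G).
\]
So the convergence \eqref{QW} is strong on $(s,s')$. By \eqref{CU}, $J^K_\ep1_{S_\ep}$ then converges strongly in $L^1(s,s')$. Since $J_\ep^K$ is bounded in $L^2(0,\bar t)$, it converges strongly in $L^1(0,\bar t)$. Now \eqref{UI} gives \eqref{R1}.

Finally, for good $s\le t$,
\[
\Ent(f^\ep_t|M_{T(t)})\le H(f^\ep_s)-H(M_{T(t)})+\frac32\Big(\frac{T_\ep(t)}{T(t)}-1\Big).
\]
Choose $s$ from a fine finite net of good times and use the continuity of $T$. This proves the second limit in \eqref{R2}. \qed

\section{The onset of runaway}

The explosion of $T$ says only that the energy leaves every bounded set. Free acceleration requires an energy of order $\ep^{-2}$, and a further delay is conceivable. The next theorem excludes such a delay.

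\subsection{Main results}

\begin{thm}\label{T3}
Assume $(H1)$--$(H3)$, and let $f^\ep$ be any solutions of \eqref{E1}. Put $U(t)=\int_{t\wedge t_*}^tE(s)\dd s$. For every $\bar t<\infty$,
\[
\lim_{\ep\to0}\ \sup_{0\le t\le\bar t}\int|\ep v-U(t)|^2f^\ep_t(v)\dd v=0 .
\]
\end{thm}

So, on this time scale, the onset is decided by $\int|E|^2\dd t$ alone. For a constant field the theorem reads as follows in the original variables.

\begin{cor}
Assume $(H1)$ and $(H3)$. Let $F^\ep$ solve \eqref{E0} with datum $f_0$ and $\mathsf E=\ep e$, $|e|=1$. Put $s_*=3/(\sigma\sqrt{T_0}\,\ep^2)$. For every $N>0$,
\[
\sup_{s\le Ns_*}\int\big|v-\ep(s-s_*)^+e\big|^2F^\ep_s(v)\dd v=o(\ep^{-2}).
\]
\end{cor}

\subsection{Proof of Theorem \ref{T3}}

The ion friction is controlled by $\int f/|v|$. A very negative $H(f)$ does not make this integral small, because $f$ may consist of a cold and a hot population. The following inequality shows that such a mixture has a large dissipation.

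\begin{lem}\label{L6}
Let $f$ be a probability density with finite energy, $H(f)\le\Lambda$ and $\sqrt f\in H^1_{loc}$. Then, with $C$ depending only on $\Lambda$,
\[
\int\frac f{|v|}\le C\,\ee^{H(f)/6}\Big\{1+\Big(\cQ_f(\xi)\int|v|^2f\Big)^{1/2}\Big\}.
\]
\end{lem}

\begin{proof}
We may assume $\cQ_f(\xi)<\infty$. Let $\omega(z)=|z|/(1+|z|^{1/2})$. For $\kappa>0$ let $\rho=(|v|^2+\kappa)^{1/2}$ and $Y(v)=v/\rho$. Then $|Y|\le1$ and $\nabla Y\ge\Pi(v)/\rho$. Since $\Pi(z):\Pi(v)\ge1$, we have $\Pi(z):\nabla Y\ge1/\rho$. Integration by parts as in Lemma \ref{L4} gives
\[
\iint ff_*\,\omega(z)\Big\{\Pi(z):\nabla Y-\frac{4z\cdot Y}{|z|^2}\Big\}=-\iint ff_*\,\omega(z)\,(\xi-\xi_*)\cdot\Pi(z)Y .
\]
We use $\omega\le|z|$ on the left. On the right we use the Cauchy--Schwarz inequality and $\omega^2|z|\le|z|^2$. Letting $\kappa\to0$, we obtain
\begin{equation}\label{HA}
\inf_v(\omega*f)(v)\int\frac f{|v|}\le4+2\Big(\cQ_f(\xi)\int|v|^2f\Big)^{1/2}.
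\end{equation}
Fix $v$ and put $\gamma=\int|v-w|^{1/2}f(w)\dd w$. The relative entropy of $f$ with respect to the probability density $c\gamma^{-6}\exp(-|v-w|^{1/2}/\gamma)$ is nonnegative. This gives $\gamma\ge c\,\ee^{-H(f)/6}\ge c\,\ee^{-\Lambda/6}$. By convexity of $x^2/(1+x)$,
\[
(\omega*f)(v)\ge\frac{\gamma^2}{1+\gamma}\ge c_\Lambda\ee^{-H(f)/6}.
\]
Together with \eqref{HA} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
If $\bar t<t_*$, the assertion follows from \eqref{R2}. So let $t_*\le\bar t$, and fix a sequence $\ep\to0$. By \eqref{EN},
\[
\sqrt{3T_\ep(t)}\le\sqrt{3T_0}+\|E\|_\infty t/\ep .
\]
Hence $\cQ_{f^\ep}(\xi^\ep)\int|v|^2f^\ep\le CD$ on $[0,\bar t]$. Let $U_\ep=\ep\int vf^\ep$. Apply \eqref{WF} to linear functions, for which the electron term vanishes. By Lemma \ref{L6} with $\Lambda=H(f_0)$,
\[
|U_\ep'-E|\le\Big(ZD\int\frac{f^\ep_t}{|v|}\Big)^{1/2}\le C\,\ee^{H(f^\ep_t)/12}(1+D).
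\]
Take $s\in(0,t_*)$ such that \eqref{EI} holds from $s$ for the whole sequence. With $\Sigma(t)=\int_s^tD$,
\[
\int_s^{\bar t}|U_\ep'-E|\dd t\le C\,\ee^{H(f^\ep_s)/12}\int_s^{\bar t}\ee^{-\Sigma/12}(1+\Sigma')\dd t\le C(\bar t+12)\,\ee^{H(f^\ep_s)/12}.
\]
The constant does not depend on $s$. By Theorem \ref{T2}, $H(f_s^\ep)\to-\frac32\log(2\pi\ee T(s))$, and $U_\ep\to0$ uniformly on $[0,s]$. Therefore
\[
\limsup_{\ep\to0}\sup_{t\le\bar t}|U_\ep(t)-U(t)|\le CT(s)^{-1/8}+\|E\|_\infty(t_*-s).
\]
Letting $s\uparrow t_*$ shows that $U_\ep\to U$ uniformly. By \eqref{EN}, uniformly in $t\le\bar t$,
\[
\int|\ep v|^2f^\ep_t=3\ep^2T_0+2\int_0^tE\cdot U_\ep\ \longrightarrow\ 2\int_0^tE\cdot U=|U(t)|^2 .
\]
Expanding $|\ep v-U|^2$ completes the proof.
\end{proof}

\section{Necessity of the tail condition}

A mass of order $\ep^2$ above the critical speed acquires velocities of order $\ep^{-1}$, and hence carries an energy of order one. This accounts for the exponent in $(H3)$. The following theorem shows that $(H3)$ is necessary, as well as sufficient, for the conclusion of Theorem \ref{T2} to hold in every field.

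\begin{thm}\label{T4}
Assume $(H1)$, and let $E_0\in\R^3\setminus\{0\}$. Suppose that, for each of the constant fields $E_0$ and $-E_0$, some family of solutions satisfies \eqref{R2} for some $0<\underline t<\bar t<t_*$. Then $(H3)$ holds.
\end{thm}

\begin{proof}
(a) Suppose instead that $r_n^4m_0(r_n)\ge c>0$ with $r_n\to\infty$. Let $\rho=\rho_n$ maximize $r^5m_0(r)$ on $[0,r_n]$, and put $\mu=m_0(\rho)$. Then $\rho^5\mu\ge cr_n$, so that
\begin{equation}\label{RE}
\rho\to\infty,\qquad\rho^4\mu\ge c,\qquad m_0(r)\le\mu(\rho/r)^5\ \text{ for }r\le\rho .
\end{equation}
Finite energy gives $\rho^2\mu\to0$. Along a subsequence, we can choose $E=\pm E_0$ such that, with $e=E/|E|$, the set $\{|v|>\rho,\ e\cdot v\ge0\}$ has $f_0$-mass at least $\mu/2$.

Take $\ep=A^2/\rho^2$, with a constant $A\ge2\delta$ to be fixed below. Then $\rho\ge2R$, $\mu\ge c\ep^2$ and $\mu/\ep\to0$. By \eqref{R2}, Lemma \ref{L5} applies with $t_\ep=\bar t$. By \eqref{RE}, $\tau_\ep\le C\mu\ep^{-2}$. Thus
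\begin{equation}\label{UP}
\sup_{t\le\bar t}m_t(\rho/12)\le C\mu,\qquad\int_0^{\bar t}D\le C .
\end{equation}

(b) Let $y(v)=|v|+2e\cdot v$. This function is convex, and $y\le3|v|$, $|\nabla y|\le3$, $e\cdot\nabla y\ge1$. Let $h\in C^2(\R)$ vanish on $(-\infty,\rho/2]$, have bounded first and second derivatives, and satisfy
\[
h'\ge0,\qquad h''\ge-4h'/\rho .
\]
Then $\psi=h(y)$ is supported in $\{|v|\ge\rho/6\}$, and $\nabla^2\psi\ge-36h'(y)\rho^{-1}I$. So there is $C_0$, depending only on $Z$, with
\[
L\psi\ge-\frac{C_0h'(y)}{\rho^2},\qquad\cK\psi(v,w)\ge-\frac{C_0h'(y)}{\rho^2}\quad\text{for }|z|\ge\rho/12 .
\]
On the other hand, $\ep E\cdot\nabla\psi\ge A^2|E|h'(y)/\rho^2$. Fix $A$ with $A^2|E|\ge4C_0$.

We apply Lemma \ref{L4} with $\lambda=\sqrt{\mu/\ep}$, which tends to zero. If $|z|<\rho/12$ and $[\psi]\ne0$, both speeds exceed $\rho/12$. By \eqref{SY} and \eqref{UP}, all such pairs together contribute at most
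\[
C\|\nabla^2\psi\|_\infty\big(\mu^2/\lambda+\ep\mu\sqrt{\lambda D}\big)=C\ep\mu\|\nabla^2\psi\|_\infty\big(\lambda+\sqrt{\lambda D}\big)
\]
in absolute value. Since $-\cL_f(\xi,\nabla\psi)=\int fL\psi$, equation \eqref{WF} gives, uniformly in $t\le\bar t$,
\begin{equation}\label{SU}
\int h(y)f^\ep_t\ge\int h(y)f_0+\frac{|E|}{2\ep}\int_0^t\!\!\int h'(y)f^\ep_s\dd v\dd s-o\Big(\frac\mu\ep\|\nabla^2\psi\|_\infty\Big).
\end{equation}

(c) First take $h_1(y)=(1-\rho/(2y))^31_{\{y\ge\rho/2\}}$. It is admissible, $\|\nabla^2\psi\|_\infty\le C\rho^{-2}$, and $h_1\ge1/8$ for $y\ge\rho$. So \eqref{SU} gives
\[
\int h_1(y)f^\ep_t\ge\mu/16-o(\mu),\qquad t\le\bar t .
\]
Next take $h_2(y)=\int_{-\infty}^yh_1$. It is admissible, $\|\nabla^2\psi\|_\infty\le C/\rho$, and $h_2(y)\le3|v|1_{\{|v|\ge\rho/6\}}$. Now \eqref{SU} gives, for large $n$,
\[
\int_{|v|\ge\rho/6}|v|f^\ep_{\bar t}\ge\frac{c\mu}\ep .
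\]
By the Cauchy--Schwarz inequality and \eqref{UP},
\begin{equation}\label{LO}
\int_{|v|\ge\rho/6}|v|^2f^\ep_{\bar t}\ge\frac{c\mu}{\ep^2}\ge c'>0 .
\end{equation}
However, \eqref{R2} and Pinsker's inequality show that $f^\ep_{\bar t}\to M_{T(\bar t)}$ in $L^1$, with convergence of the second moments. Since $\rho\to\infty$, the left side of \eqref{LO} tends to zero. This contradiction proves $(H3)$.
\end{proof}

\end{document}
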